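\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Bim}{{\rm Bim}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\bx}{\boxtimes}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newenvironment{pf}{\par\noindent{\it Proof.}}{\hfill$\Box$\par\medskip}

\title{Longo-Rehren towers and the centers of bicommutant categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We will prove that every unitary modular category, completed under countable
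direct sums, is the Drinfeld center of a bicommutant category in the sense of
Henriques. This was known for quantum doubles of unitary fusion categories and
for the modular categories that come from conformal nets. In fact, our result
holds for every unitary braided fusion category, degenerate or not, and the
bicommutant category can be taken to be a full subcategory of the bimodules
over the injective type III$_1$ factor.

For the proof, we will alternate the Longo-Rehren construction and
$\alpha$-induction infinitely many times. The resulting tower of factors
defines two tensor categories of bimodules. We will show that each is the
commutant of the other, and that their intersection is one chiral half of the
quantum double.
\end{abstract}

\section{Introduction}
The quantum double turns a fusion category into a modular category. In
subfactor theory it is produced by the Longo-Rehren inclusion \cite{LR, Izumi},
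and in category theory it is the Drinfeld center \cite{Muger}. Not every
modular category is obtained in this way. The double of a modular category
$\cB$ is the product of $\cB$ and its reverse $\cB^{rev}$, but the chiral half
$\cB$ alone is the center of a fusion category only when its Witt class
vanishes \cite{DMNO}. This fails already for the Fibonacci category.

The failure matters in topological quantum field theory. When a three
dimensional theory is extended down to points, its value on the circle should
be the center of its value on the point. So one looks for a tensor category, in
general an infinite one, whose center is a given modular category. For
Chern-Simons theory with a torus as gauge group, Freed, Hopkins, Lurie and
Teleman found one whose center is correct up to an extra factor \cite{FHLT}. In
\cite{H1}, Henriques formulated the question for general Chern-Simons theories,
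and proposed that the answer should be a {\it bicommutant category}. This is a
tensor category of bimodules over an injective factor which is equivalent to
its own double commutant, in analogy with a von Neumann algebra.

Two sources of modular centers have been found. Henriques and Penneys proved
that a unitary fusion category becomes a bicommutant category once infinite
direct sums are added \cite{HP}, and this accounts for the quantum doubles.
Henriques proved that the solitons of a completely rational conformal net form
a bicommutant category, whose center is the representation category of the net
\cite{H1, H2}. According to the recent preprint \cite{OAI}, every strongly
rational unitary vertex operator algebra gives such a net. To reach all unitary
modular categories along this route, one would need the reconstruction
conjecture, that each of them comes from a chiral conformal field theory. That
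conjecture is open; see \cite{DLRW} for recent work on a special case. There
are also two general solutions which change the framework. Kong and Zheng use
enriched categories and an enriched center \cite{KZ}, and Freed, Scheimbauer
and Teleman enlarge the 3-category of fusion categories \cite{FST}. To our
knowledge, it has remained open whether every unitary modular category is the
center of a bicommutant category.

In this paper, we will answer this question affirmatively. Given a unitary
braided fusion category $\cB$ and an injective factor $\cR$ not of type I, we
construct a full tensor subcategory $\cT$ of the $\cR$-$\cR$ bimodules such
that $\cT\simeq\cT''$ and the center of $\cT$ consists exactly of the countable
direct sums of objects of $\cB$, with the given braiding
(Theorem \ref{main2}). When $\cB$ is modular, $\cT$ and $\cT'$ together have
trivial commutant, as for a factor. If the factor is not required to be
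injective, $\cB$ may have countably many irreducible objects
(Theorem \ref{main1}). The braiding is allowed to be degenerate, which never
happens for a completely rational net \cite{KLM}.

Our starting point is the work of Sato \cite{Sato}, who computed the quantum
double of a degenerate braided system by comparing two nested Longo-Rehren
inclusions. He generates the larger factor by charged operators $\psi$, writes
the $\alpha$-induction of \cite{LR, Xu, BE} on them as
$\alpha_\lambda(\psi)=\varepsilon(\lambda,\rho)^*\psi$, and reads off from this
formula which sectors survive and which intertwiners appear. We run this method
along an infinite chain of Longo-Rehren inclusions. At each step,
$\alpha$-induction carries one chiral half of the double to the larger factor,
and this half is used to build the next inclusion. Only this half is left in
the limit.

Some other ideas are borrowed as well. Our two categories are modeled on the
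approximately inner and the centrally trivial bimodules of Popa. Chen, Jones
and Penneys constructed a braiding between those, and recovered quantum doubles
from Jones towers of non-Gamma factors \cite{CJP}. That invariant is trivial
for the injective II$_1$ factor, so we use a fixed tower in place of central
sequences. Our commutation theorem is a categorical relative of Connes'
description of the centrally trivial automorphisms of a McDuff factor as a
commutant \cite{C1}. The main difficulty is that half-braidings are additional
data, so that unexpected ones have to be excluded. We do this with infinite
relative tensor products of bimodules.

The plan of the article is the following. \\
In Sec.2, we fix notation and state the results that we quote. In Sec.3, we
construct the tower. In Sec.4, we define two categories $\cS$ and $\cT$ and
compute their intersection. In Sec.5, we will prove that they are each other's
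commutants. In Sec.6, we pass to an arbitrary injective factor and obtain the
main theorem.

\section{Preliminaries}
\subsection{Bimodules and braided systems}
{\it Bounded vectors.}
All Hilbert spaces are separable, and all von Neumann algebras have separable
preduals. Square brackets denote closed linear spans. For a factor $M$, we
write $\Bim(M)$ for the category of $M$-$M$ bimodules and bounded bimodule
maps. Its tensor product is the relative tensor product $\bx$, and its unit is
$L^2M$.

Let $M$ be a II$_1$ factor with trace $\tau$, and let $Y\in\Bim(M)$. A vector
$\xi\in Y$ is {\it right bounded} if $\|\xi x\|\le c\|x\|_2$ for some $c$ and
all $x\in M$. Such vectors have an $M$-valued inner product $\ip{\xi}{\xi'}$,
linear in $\xi'$. Left bounded vectors are defined similarly. We call a vector
{\it bounded} if it is both, and these vectors are dense in $Y$. The vector
$\xi\bx\eta$ makes sense if $\xi$ is right bounded or $\eta$ is left bounded,
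and we then have the bounded operator
\[
 L_\xi:\eta\longmapsto\xi\bx\eta \qquad\text{or}\qquad
 R_\eta:\xi\longmapsto\xi\bx\eta ,
\]
respectively. We call $\xi$ {\it tracial} if $\|x\xi\|=\|\xi x\|=\|x\|_2$ for
all $x\in M$. In this case $L_\xi$ and $R_\xi$ are isometries. A {\it right
basis} is a finite family of right bounded vectors $\xi_i$ with
$\zeta=\sum_i\xi_i\ip{\xi_i}{\zeta}$ for every right bounded $\zeta$. It exists
when $Y$ has finite right dimension.

\medskip\noindent
{\it Central vectors.}
For a von Neumann subalgebra $N\subset M$, we put $N^c=N'\cap M$ and
\[
 Y^N=\{\xi\in Y \mid x\xi=\xi x \text{ for all } x\in N\}.
\]
This is an $N^c$-$N^c$ bimodule, and $(L^2M)^N=L^2(N^c)$. The projection of
$\xi$ onto $Y^N$ lies in the closed convex hull of the vectors $v\xi v^*$, with
$v\in N$ unitary. Hence the bounded vectors are dense in $Y^N$. Inner products
of right bounded vectors of $Y^N$ belong to $N^c$. Therefore we have a unitary
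\begin{equation}\label{ind}
 Y^N\bx_{N^c}L^2M\longrightarrow [Y^NM],\qquad \xi\bx x\longmapsto\xi x .
\end{equation}
It is left $N^c$-linear and right $M$-linear, and the left action of $N$ on
$[Y^NM]$ corresponds to its left action on $L^2M$.

\medskip\noindent
{\it Endomorphisms.}
Let $N$ be a II$_1$ factor. We put $A=N\bar\otimes B(\ell^2)$, denote the
matrix units of $B(\ell^2)$ by $e_{ij}$, set $p=1\otimes e_{11}$ and normalize
the trace by $\Tr(p)=1$. A normal unital endomorphism $\rho$ of $A$ defines a
bimodule over $pAp=N$ by
\[
 X_\rho=\rho(p)L^2(A)p,\qquad x\cdot\xi\cdot y=\rho(x)\xi y .
\]
Every nonzero bimodule is of this form, and the bimodule maps from $X_\rho$ to
$X_\sigma$ are the left multiplications by the elements of
\[
 \Hom(\rho,\sigma)=\{t\in A\mid t\rho(x)=\sigma(x)t \text{ for all }x\in A\}.
\]
The right bounded vectors form $\rho(p)Ap$, with $\ip{\xi}{\eta}=\xi^*\eta$.
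We identify $X_\rho\bx X_\sigma$ with $X_{\sigma\rho}$ by
$\xi\bx\eta=\sigma(\xi)\eta$.

\medskip\noindent
{\it Braided systems.}
By a {\it unitary braided category} $\cB$ we mean a rigid $C^*$-tensor category
with irreducible unit, direct sums, subobjects, a unitary braiding $c$, and at
most countably many classes of irreducible objects. It is {\it fusion} if there
are finitely many classes. A fusion one is {\it modular} if the unit is the
only irreducible object whose double braiding with every object is trivial. We
write $\cB^\oplus$ for the completion of $\cB$ under countable orthogonal
direct sums. In the fusion case this is the category
$\cB\otimes_{\rm Vec}{\rm Hilb}$ of \cite{H1, HP}.

A {\it braided system} on $N$ is a set $\Delta$ of endomorphisms of $A$,
containing $id$ and closed under composition, with unitaries
$\varepsilon(\lambda,\rho)\in\Hom(\lambda\rho,\rho\lambda)$, subject to two
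conditions. First, $\Delta$ with all its intertwiners (and a zero object) is a
unitary braided category. Second, $\Tr\circ\rho=d(\rho)\Tr$ for
$\rho\in\Delta$, where $d$ is the categorical dimension. Since $X_{\bar\rho}$
is the conjugate of $X_\rho$, the second condition says that the left and right
dimensions of each $X_\rho$ are equal to $d(\rho)$. The braiding satisfies
$\varepsilon(id,\rho)=\varepsilon(\rho,id)=1$ and
\begin{gather}
 t\,\varepsilon(\lambda,\sigma)=\varepsilon(\lambda,\rho)\lambda(t),\qquad
 \rho(s)\varepsilon(\lambda,\rho)=\varepsilon(\mu,\rho)s, \label{nat}\\
 \varepsilon(\lambda,\rho\sigma)
 =\rho(\varepsilon(\lambda,\sigma))\varepsilon(\lambda,\rho),\qquad
 \varepsilon(\lambda\mu,\rho)
 =\varepsilon(\lambda,\rho)\lambda(\varepsilon(\mu,\rho)) \label{hex}
\end{gather}
for $t\in\Hom(\sigma,\rho)$ and $s\in\Hom(\lambda,\mu)$. We say that $\Delta$
{\it realizes} $\cB$ if the bimodules $X_\rho$, with the braiding
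$c_{X_\rho,X_\lambda}=\varepsilon(\lambda,\rho)$, form a category unitarily
braided equivalent to $\cB$.

Every $\cB$ has a fully faithful unitary tensor functor into the bimodules over
a II$_1$ factor $N$, with left and right dimensions equal to $d$ \cite{BHP}.
If $\cB$ is fusion, $N$ can be taken injective \cite{HY}. Transporting the
braiding, we get a braided system on $N$ which realizes $\cB$.

\medskip\noindent
{\it The Longo-Rehren inclusion.}
Let $\Delta$ be a braided system on $N$, and let $\Delta_0$ be a set of
representatives of its irreducible classes. There is a II$_1$ factor
$\tilde N\supset N\bar\otimes N^{op}$ such that
\begin{equation}\label{LRdec}
 L^2\tilde N\cong\bigoplus_{\rho\in\Delta_0}X_\rho\otimes X_\rho^{op}
\end{equation}
as bimodules over $N\bar\otimes N^{op}$. Here $X_\rho^{op}$ is the conjugate
Hilbert space of $X_\rho$, viewed as an $N^{op}$-$N^{op}$ bimodule. See
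\cite{LR, Masuda} and Section 5 of \cite{NY}. We call $\tilde N$ the
{\it Longo-Rehren factor}, and we identify $N$ with $N\otimes1$. Only the
summand $\rho=id$ has vectors which are central for $K=1\otimes N^{op}$. Hence
\begin{equation}\label{Kcom}
 K'\cap\tilde N=N .
\end{equation}
If $N$ is injective and $\Delta_0$ is finite, then $\tilde N$ contains an
injective subfactor of finite index, and so it is injective.

\subsection{Commutants of tensor categories}
We follow \cite{H1, HP}. Let $M$ be a factor, and let $\cT$ be a full
subcategory of $\Bim(M)$ which contains $L^2M$ and is closed under $\bx$ and
conjugation. A {\it half-braiding} of $Y\in\Bim(M)$ with $\cT$ is a family of
unitary bimodule maps $e_W:Y\bx W\to W\bx Y$, natural in $W\in\cT$, such that
\begin{equation}\label{hb}
 e_{W\bx V}=(1\bx e_V)(e_W\bx1).
\end{equation}
This forces $e_{L^2M}=1$. The pairs $(Y,e)$, with the bimodule maps compatible
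with the half-braidings, form a tensor category $\cT'$, the {\it commutant} of
$\cT$. The pairs with $Y\in\cT$ form the {\it center} $Z(\cT)$, which is
braided by the maps $e_W$.

Applying the same definition to the forgetful functor $\cT'\to\Bim(M)$, we
obtain $\cT''$. There is a canonical functor $\cT\to\cT''$, which gives $W$ the
half-braiding whose value at $(Y,e)$ is $e_W^{-1}$.

\begin{defn}
We call $\cT$ a bicommutant category if $M$ is injective and the canonical
functor $\cT\to\cT''$ is an equivalence.
\end{defn}

\noindent
In \cite{H1} the factor is of type III$_1$. The definitions in \cite{H1, HP}
also allow categories which are not full in $\Bim(M)$, but we will not need
these.

\section{$\alpha$-induction and the Longo-Rehren tower}

Let $\Delta$ be a braided system on $N$, and let $\tilde N\supset N$ be, for
the moment, any II$_1$ factor. We put $B=\tilde N\bar\otimes B(\ell^2)\supset A$
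and write $E:B\to A$ for the trace preserving conditional expectation. The
spaces of charged operators are
\[
 F(\rho)=\{\psi\in B\mid \psi x=\rho(x)\psi\text{ for all }x\in A\},
 \qquad\rho\in\Delta .
\]
Let $B_0$ be the linear span of the products $x\psi$ with $x\in A$,
$\psi\in F(\rho)$, $\rho\in\Delta$. It is an algebra because
$F(\rho)F(\sigma)\subset F(\rho\sigma)$. It is also self-adjoint. Indeed, take
$r\in\Hom(id,\bar\rho\rho)$ and $\bar r\in\Hom(id,\rho\bar\rho)$ with
$\rho(r^*)\bar r=1$. For $\psi\in F(\rho)$ we then have
$\psi^*\bar r\in F(\bar\rho)$ and $\psi^*=r^*\psi^*\bar r$. We call $\tilde N$
a {\it $\Delta$-extension} of $N$ if $B_0$ is weakly dense in $B$.

The next lemma takes the formula of \cite{Sato} as the definition of
$\alpha$-induction. The index of $N\subset\tilde N$ may be infinite.

\begin{lem}\label{alpha}
Let $\tilde N$ be a $\Delta$-extension. Each $\lambda\in\Delta$ extends to a
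unique normal endomorphism $\alpha_\lambda$ of $B$ such that
\begin{equation}\label{alphaf}
 \alpha_\lambda(\psi)=\varepsilon(\lambda,\rho)^*\psi,\qquad
 \psi\in F(\rho),\ \rho\in\Delta .
\end{equation}
It fixes $A'\cap B$ pointwise. Moreover, $E\alpha_\lambda=\lambda E$,
$\alpha_\lambda\alpha_\mu=\alpha_{\lambda\mu}$ and
$\Hom(\lambda,\mu)\subset\Hom(\alpha_\lambda,\alpha_\mu)$.
\end{lem}

\begin{pf}
Put $\alpha(x\psi)=\lambda(x)\varepsilon(\lambda,\rho)^*\psi$. For
$\psi\in F(\rho)$ and $\phi\in F(\sigma)$, the element $t=E(\psi\phi^*)$
belongs to $\Hom(\sigma,\rho)$, and (\ref{nat}) gives
$\varepsilon(\lambda,\rho)^*t\,\varepsilon(\lambda,\sigma)=\lambda(t)$. Hence
\begin{equation}\label{Eid}
 E(\alpha(a)\alpha(b)^*)=\lambda(E(ab^*))
\end{equation}
for all finite sums $a,b$ of products $x\psi$. Since $E$ is faithful, $\alpha$
is a well-defined linear map of $B_0$ into itself. Taking $b=1$ gives
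$E\alpha=\lambda E$. The map is multiplicative, since (\ref{hex}) gives
\begin{align*}
 \alpha(x\psi)\alpha(y\phi)
 &=\lambda(x)\varepsilon(\lambda,\rho)^*\rho\lambda(y)
   \rho(\varepsilon(\lambda,\sigma)^*)\psi\phi\\
 &=\lambda(x\rho(y))\varepsilon(\lambda,\rho\sigma)^*\psi\phi
 =\alpha(x\psi y\phi).
\end{align*}
Together with (\ref{Eid}), this shows that $z=\alpha(b)^*-\alpha(b^*)$
satisfies $E(\alpha(a)z)=0$ for all $a\in B_0$. As $A\alpha(B_0)$ spans $B_0$,
we get $E(z^*z)=0$. So $\alpha$ is a $*$-homomorphism.

Let $\varphi$ be a faithful normal state of $A$. Both $\varphi E$ and
$\varphi\lambda E$ are faithful normal states of $B$, and
$\varphi E\alpha=\varphi\lambda E$ on $B_0$. By the uniqueness of the GNS
representation, $\alpha$ extends to a normal endomorphism of $B$. It fixes
$F(id)=A'\cap B$. The last two claims are clear on $A$, and on $F(\rho)$ they
are the second equations of (\ref{hex}) and (\ref{nat}).
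\end{pf}

\begin{lem}\label{LRstep}
Let $\tilde N$ be the Longo-Rehren factor. Then it is a $\Delta$-extension, the
range projections of the elements of each $F(\rho)$ have supremum $1$, and
$\Hom(\alpha_\lambda,\alpha_\mu)=\Hom(\lambda,\mu)$.
\end{lem}

\begin{pf}
Let $f:X_\rho\to L^2\tilde N=pL^2(B)p$ be an $N$-$N$ bimodule map, and let
$\{b_j\}$ be a right basis of $X_\rho$. Put
$h=\sum_jb_jf(b_j)^*\in\rho(p)L^2(B)p$. Then $f(\xi)=h^*\xi$ for right bounded
$\xi$, and $hx=\rho(x)h$ for $x\in pAp$. In particular, $h^*h$ commutes with
$pAp$. So the bounded operators $h_k=h\,1_{[0,k]}(h^*h)$ satisfy the same
relation as $h$, and they converge to $h$ in $L^2$. The operator
$\psi_k=\sum_i\rho(e_{i1})h_ke_{1i}$ belongs to $F(\rho)$, and $\psi_kp=h_k$.
Thus the range of $f$ lies in the closure of $pB_0p$.

By (\ref{LRdec}), the ranges of these maps $f$ span a dense subspace of
$L^2\tilde N$, so $B_0$ is weakly dense in $B$. We also see that $F(\rho)\ne0$
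for irreducible $\rho$.

Let $q\in B$ be the supremum in the statement. The space $F(\rho)$ is stable
under left multiplication by $\rho(A)$ and by $K=K\otimes 1\subset A'\cap B$,
so $q$ commutes with both. By (\ref{Kcom}), $q\in\Hom(\rho,\rho)$. Hence $q=1$
for irreducible $\rho$. The general case follows from
$\Hom(\sigma,\rho)F(\sigma)\subset F(\rho)$.

Finally, an element of $\Hom(\alpha_\lambda,\alpha_\mu)$ commutes with $K$, so
it belongs to $A$.
\end{pf}

It follows that the endomorphisms $\alpha_\lambda$ form a braided system on
$\tilde N$, with the same intertwiners and the same operators $\varepsilon$ as
$\Delta$. So the construction can be repeated.

From now on, we fix a unitary braided category $\cB$ and a braided system
$\Delta=\Delta^{(0)}$ on $M_0$ realizing it. If $\cB$ is fusion, we take $M_0$
injective. Let $M_{n+1}$ be the Longo-Rehren factor of $(M_n,\Delta^{(n)})$,
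and let $\Delta^{(n+1)}$ consist of the endomorphisms
$\lambda^{(n+1)}=\alpha_{\lambda^{(n)}}$. We obtain the {\it Longo-Rehren tower}
\[
 M_0\subset M_1\subset M_2\subset\cdots\subset M,
\]
where the II$_1$ factor $M$ is the completion of the union with respect to the
trace. It is injective if $\cB$ is fusion. We put
\[
 Q_n=M_n'\cap M,\qquad K_{n+1}=1\otimes M_n^{op}\subset Q_n\cap M_{n+1},\qquad
 D_n=M_0\vee K_1\vee\cdots\vee K_n .
\]
Let $A_n$ and $A_\infty$ be the tensor products of $M_n$ and $M$ with
$B(\ell^2)$, and let $F_n(\rho)\subset A_\infty$ be the space of charged
operators for $\rho^{(n)}$. Note that $F_m(\rho)\subset F_n(\rho)$ for
$m\ge n$.

Each $A_{m+1}$ is generated by $A_m$ and the spaces $F_m(\rho)\cap A_{m+1}$.
Hence $M$ is a $\Delta^{(n)}$-extension of $M_n$ for every $n$, and
Lemma \ref{alpha} extends $\lambda^{(n)}$ to $A_\infty$. By (\ref{alphaf}) and
induction on $m\ge n$, this extension agrees with $\lambda^{(m)}$ on $A_m$. So
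it does not depend on $n$, and we denote it again by $\lambda$. From here on,
$X_\lambda$ means the $M$-$M$ bimodule $\lambda(p)L^2(A_\infty)p$. Its right
bounded vectors are bounded, because $\Tr\circ\lambda=d(\lambda)\Tr$.

\begin{prop}\label{tower}
The following hold for every $n$.
\begin{itemize}
\item[\rm(i)] $Q_n$ is a {\rm II}$_1$ factor and $Q_n'\cap M=M_n$.
\item[\rm(ii)] The bimodules $X_\lambda$ form a full tensor subcategory of
$\Bim(M)$ equivalent to $\cB$.
\item[\rm(iii)] Each $X_\lambda$ has a right basis in $X_\lambda^{M_n}$, and
also one in $X_\lambda^{Q_n}$.
\item[\rm(iv)] The elements $\ip{\eta}{\xi}$, with $\lambda\in\Delta$ and
bounded $\eta\in X_\lambda^{Q_n}$, $\xi\in X_\lambda^{M_n}$, span a weakly
dense subspace of $M$.
\item[\rm(v)] $D_n'\cap M=Q_n$.
\end{itemize}
\end{prop}

\begin{pf}
(i) Let $x\in Q_n'\cap M$ and $m>n$. The expectation of $x$ onto $M_m$ commutes
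with $K_m,\dots,K_{n+1}$. By repeated use of (\ref{Kcom}), it lies in $M_n$.
Letting $m\to\infty$ gives $x\in M_n$. So the center of $Q_n$ is contained in
that of $M_n$, and $Q_n$ is a factor. It contains the II$_1$ factor $K_{n+1}$.

(ii) The extended endomorphisms fix $Q_0\otimes1$ pointwise. By (i), their
intertwiners lie in $A_0$. Now apply Lemma \ref{alpha}.

(iii) We have
\begin{equation}\label{vectors}
 F_n(\lambda)p\subset X_\lambda^{M_n},\qquad
 \lambda(p)A_np\subset X_\lambda^{Q_n}.
\end{equation}
In both sets the range projections have supremum $\lambda(p)$. For the first
set this is Lemma \ref{LRstep}, and for the second it holds because $A_n$ is a
factor. Hence $X_\lambda=[X_\lambda^NM]$ for $N=M_n$ and for $N=Q_n$. By
(\ref{ind}), $X_\lambda^N$ has finite right dimension over the II$_1$ factor
$N^c$, and a right basis of it is a right basis of $X_\lambda$.

(iv) The elements $px\psi p=\ip{\lambda(p)x^*p}{\psi p}$, with $x\in A_n$ and
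$\psi\in F_n(\lambda)$, span a weakly dense subspace of $pA_\infty p$.

(v) Let $b\in A_\infty$ commute with $A_0,K_1,\dots,K_n$, and let $E_n$ be the
expectation onto $A_n$. Take $\psi\in F_n(\rho)$ and put $t=E_n(\psi b)$. Since
$\rho$ fixes $K_1,\dots,K_n$ pointwise, $\psi$ commutes with these algebras,
and so does $t$. By (\ref{Kcom}), $t\in A_0$. We also have $tx=\rho(x)t$ for
$x\in A_0$. Thus $t\in\Hom(id,\rho^{(0)})=\Hom(id,\rho^{(n)})$. For $y\in A_n$
it follows that
\[
 E_n(\psi(by-yb))=ty-\rho(y)t=0 .
\]
The spaces $A_nF_n(\rho)$ span a weakly dense subspace of $A_\infty$, so
$by=yb$.
\end{pf}

\section{The categories $\cS$ and $\cT$}

\begin{lem}\label{twosided}
Let $N$ be $M_n$ or $Q_n$. Then $[MW^N]=[W^NM]$ for every $W\in\Bim(M)$.
\end{lem}

\begin{pf}
Let $w\in W^N$ and $X=X_\lambda$, and let $\xi\in X^N$ and $\eta\in X^{N^c}$ be
bounded. Take right bases $\{\xi_i\}\subset X^N$ and
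$\{\eta_j\}\subset X^{N^c}$ of $X$, and put
\[
 w_i=\sum_j\ip{\xi}{\eta_j}\,w\,\ip{\eta_j}{\xi_i}.
\]
Inner products of vectors of $X^{N^c}$ lie in $(N^c)^c=N$, so they commute with
$w$. For $y\in N$ we therefore have
\begin{align*}
 yw_i&=\sum_j\ip{\xi}{y\eta_j}\,w\,\ip{\eta_j}{\xi_i}
 =\sum_{j,k}\ip{\xi}{\eta_k}\ip{\eta_k}{y\eta_j}\,w\,\ip{\eta_j}{\xi_i}\\
 &=\sum_k\ip{\xi}{\eta_k}\,w\,\ip{\eta_k}{y\xi_i}=w_iy .
\end{align*}
So $w_i\in W^N$. For the same reason,
\[
 \sum_iw_i\ip{\xi_i}{\eta}=\sum_j\ip{\xi}{\eta_j}\,w\,\ip{\eta_j}{\eta}
 =\ip{\xi}{\eta}w .
\]
By Proposition \ref{tower} (iv), with adjoints taken when $N=M_n$, we conclude
that $Mw\subset[W^NM]$. The other inclusion follows by applying this to the
conjugate of $W$.
\end{pf}

\begin{defn}
We define two full subcategories of $\Bim(M)$ by
\begin{align*}
 \cS&=\{Y\mid Y=[Y^{M_n}M]\text{ for every }n\},\\
 \cT&=\{W\mid \textstyle\bigcup_nW^{Q_n}\text{ is dense in }W\}.
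\end{align*}
\end{defn}

Both are closed under subbimodules and countable direct sums. Both are closed
under conjugation, where for $\cS$ we use Lemma \ref{twosided}. Both are closed
under $\bx$, since a product of bounded central vectors is central. More
precisely, for $Y,Y'\in\cS$ the products of bounded $M_n$-central vectors
generate $Y\bx Y'$ as a right module, and also as a left module. By
Proposition \ref{tower} (iii) and $X_\lambda^{Q_0}M_n\subset X_\lambda^{Q_n}$,
each $X_\lambda$ belongs to both categories.

\begin{lem}\label{flip}
For $Y\in\cS$ and $W\in\cT$ there is a unique unitary bimodule map
$u_{Y,W}:Y\bx W\to W\bx Y$ such that
\begin{equation}\label{flipf}
 u_{Y,W}(\xi\bx\eta)=\eta\bx\xi
\end{equation}
for all $n$ and all bounded $\xi\in Y^{M_n}$, $\eta\in W^{Q_n}$. It is natural
in both variables. The maps $u_{Y,\,\cdot}$ are a half-braiding of $Y$ with
$\cT$, and the maps $u_{\,\cdot,W}^{-1}$ are a half-braiding of $W$ with $\cS$.
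\end{lem}

\begin{pf}
Fix $n$. Let $H_n$ and $H_n'$ be the closed right submodules generated by the
vectors $\xi\bx\eta$ and $\eta\bx\xi$ in (\ref{flipf}), respectively. Since
$\ip{\xi}{\xi'}\in Q_n$ and $\ip{\eta}{\eta'}\in M_n$, we have
\[
 \ip{\xi\bx\eta}{\xi'\bx\eta'}=\ip{\eta}{\eta'}\ip{\xi}{\xi'}
 =\ip{\xi}{\xi'}\ip{\eta}{\eta'}=\ip{\eta\bx\xi}{\eta'\bx\xi'} .
\]
So (\ref{flipf}) defines a right $M$-linear unitary $u_n:H_n\to H_n'$. It is
also left $M_n$-linear, as $x(\xi\bx\eta)=\xi\bx x\eta$ for $x\in M_n$.

Projecting $Y=[Y^{M_{n+1}}M]$ onto $Y^{M_n}$, we get
$Y^{M_n}=[Y^{M_{n+1}}Q_n]$. For $q\in Q_n$ and $\eta\in W^{Q_n}$ we have
$\xi q\bx\eta=(\xi\bx\eta)q$ and $\eta\bx\xi q=(\eta\bx\xi)q$. Hence
$H_n\subset H_{n+1}$, and $u_{n+1}$ extends $u_n$.

The union of the $H_n'$ is dense by the definitions of $\cS$ and $\cT$. The
closure of the union of the $H_n$ is invariant under the left action of every
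$M_n$, hence of $M$. So it contains the vectors $x\xi\bx\eta$, $x\in M$, and by
Lemma \ref{twosided} it is all of $Y\bx W$. Thus the $u_n$ define the required
unitary, and it is unique.

Naturality is clear from (\ref{flipf}). The identity (\ref{hb}) in the two
variables follows by evaluating on the vectors $\xi\bx\eta\bx\eta'$ and
$\xi\bx\xi'\bx\eta$, which generate the respective triple products as left
modules.
\end{pf}

By continuity, (\ref{flipf}) remains true when only one of $\xi$, $\eta$ is
bounded.

\begin{prop}\label{intersection}
The objects of $\cS\cap\cT$ are exactly the countable direct sums of the
bimodules $X_\lambda$, and $u_{X_\rho,X_\lambda}=\varepsilon(\lambda,\rho)$.
Thus $\cS\cap\cT$, braided by $u$, is equivalent to $\cB^\oplus$.
\end{prop}

\begin{pf}
We first note that
\begin{equation}\label{control}
 Y^{D_m}=Y^{M_m}\qquad\text{for all }Y\in\cS\text{ and all }m .
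\end{equation}
Indeed, let $\xi\in Y^{M_m}$ be bounded. The map $x\mapsto\xi x$ from $L^2M$ to
$Y$ is an $M_m$-$M_m$ bimodule map. By Proposition \ref{tower} (v), the
projection onto $Y^{D_m}$ therefore sends $\xi x$ to
$\xi E_{Q_m}(x)\in Y^{M_m}$.

Next, let $X,Y\in\cS$, and let $f:X^{M_n}\to Y^{M_n}$ be a $Q_n$-$Q_n$ bimodule
map. We claim that $f$ extends to an $M$-$M$ bimodule map $X\to Y$. By
(\ref{ind}), it extends to a right $M$-linear map $\tilde f=f\bx1$, which
commutes with the left actions of $M_n$ and $Q_n$. For $m\ge n$ we have
$D_m\subset M_n\vee Q_n$, so $\tilde f$ sends $X^{D_m}$ into $Y^{D_m}$. By
(\ref{control}), it sends $X^{M_m}$ into $Y^{M_m}$. Hence
\[
 \tilde f(y\xi x)=\tilde f(\xi)yx=y\tilde f(\xi x),\qquad
 y\in M_m,\ \xi\in X^{M_m},\ x\in M .
\]
So $\tilde f$ is left $M_m$-linear for all $m$, which proves the claim.

Now let $Y\in\cS\cap\cT$ be nonzero. Choose $n$ and a nonzero bounded vector
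$\zeta\in Y^{Q_n}$. The map $L_\zeta^*:Y\to L^2M$ is nonzero, left $Q_n$-linear
and right $M$-linear. Its restriction $g$ to $Y^{M_n}$ is therefore a nonzero
$Q_n$-$Q_n$ bimodule map. In the same way, each bounded
$\eta\in X_\lambda^{Q_n}$ gives a $Q_n$-$Q_n$ bimodule map
$g_\eta:X_\lambda^{M_n}\to L^2M$, $\xi\mapsto\ip{\eta}{\xi}$. By
Proposition \ref{tower} (iv), the ranges of the $g_\eta$ span a dense subspace
of $L^2M$. So $g^*g_\eta\ne0$ for some $\lambda$ and $\eta$. By the claim,
there is a nonzero bimodule map $X_\lambda\to Y$, and hence $Y$ contains an
irreducible $X_\mu$. Since $\cS\cap\cT$ is closed under subbimodules, a maximal
orthogonal family of such subbimodules exhausts $Y$.

Finally, take $\xi=\psi p$ with $\psi\in F_0(\rho)$, and
$\eta\in\lambda(p)A_0p$, as in (\ref{vectors}). By (\ref{alphaf}),
\[
 \xi\bx\eta=\lambda(\psi p)\eta=\varepsilon(\lambda,\rho)^*\psi\eta,\qquad
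 \eta\bx\xi=\rho(\eta)\psi p=\psi\eta .
\]
The vectors $\psi\eta$ generate $X_{\rho\lambda}$ as a right module, so
$u_{X_\rho,X_\lambda}=\varepsilon(\lambda,\rho)$.
\end{pf}

\section{The commutants of $\cS$ and $\cT$}

\begin{prop}\label{commT}
If $(Y,e)\in\cT'$, then $Y\in\cS$ and $e_W=u_{Y,W}$ for all $W\in\cT$.
\end{prop}

\begin{pf}
Fix $n$, and put $Q=Q_n$, $H=L^2M\bx_QL^2M$ and $\omega=1\bx_Q1\in H$. The
vector $\omega$ is tracial, and $M_m\omega M_m\subset H^{Q_m}$ for $m\ge n$.
Hence $H\in\cT$. Each $a\in M_n$ commutes with $Q$, so it defines two bimodule
endomorphisms of $H$,
\[
 \pi(a):x\omega y\longmapsto xa\omega y,\qquad
 \pi'(a):x\omega y\longmapsto x\omega ay .
\]
These give two $M_n$-$M_n$ bimodule structures on each of
\[
 Y\bx H=Y\bx_QL^2M,\qquad H\bx Y=L^2M\bx_QY .
\]
In the first structure, the left action is the usual one and the right action
is $\pi$. In the second, the left action is $\pi'$ and the right action is the
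usual one. By naturality, $e_H$ respects both. The isometry
$R_\omega:Y\to Y\bx H$ is a bimodule map for the first structure, and the
isometry $L_\omega:Y\to H\bx Y$ is one for the second.

Since $M_n'\cap M=Q$, the central vectors of $H\bx Y$ for the first structure
form the subspace $L^2Q\bx_QY=\omega\bx Y$. They generate $H\bx Y$ as a left
$M$-module. The map $R_\omega^*e_H^{-1}:H\bx Y\to Y$ is surjective and left
$M$-linear, and it sends these vectors into $Y^{M_n}$. Hence $Y=[MY^{M_n}]$.
As $n$ is arbitrary, Lemma \ref{twosided} gives $Y\in\cS$.

Let $\xi\in Y^{M_n}$. The vector $\xi\bx\omega$ is central for both structures,
and so is its image under $e_H$. Therefore
\[
 e_H(\xi\bx\omega)=\omega\bx\xi'\qquad\text{for some }\xi'\in Y^{M_n}.
\]
Let $W\in\cT$, and let $\eta\in W^Q$ be bounded. The $Q$-$Q$ bimodule map
$L^2Q\to W$, $q\mapsto q\eta$, induces an $M$-$M$ bimodule map
\[
 H\longrightarrow L^2M\bx_QW\bx_QL^2M=H\bx W\bx H,\qquad
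 \omega\longmapsto\omega\bx\eta\bx\omega .
\]
We compute $e_{H\bx W\bx H}(\xi\bx\omega\bx\eta\bx\omega)$ in two ways. By
naturality with respect to this map, it is
\[
 \omega\bx\eta\bx\omega\bx\xi'=(1\bx1\bx e_H)(\omega\bx\eta\bx\xi\bx\omega).
\]
By (\ref{hb}), it is
\[
 (1\bx1\bx e_H)(\omega\bx e_W(\xi'\bx\eta)\bx\omega).
\]
Hence $e_W(\xi'\bx\eta)=\eta\bx\xi$. The choice $W=L^2M$, $\eta=1$ shows that
$\xi'=\xi$. Thus $e_W$ satisfies (\ref{flipf}).
\end{pf}

In $\cS$ we have no test object as explicit as $H$. Instead, we will build one
from the given half-braiding. This requires two lemmas.

\begin{lem}\label{complete}
Let $W\in\cS$, and let $\xi\in W^{M_n}$ be bounded. There are $t>0$,
$V\in\cS$ and $\zeta\in V^{M_n}$ such that $t\xi\oplus\zeta$ is tracial.
\end{lem}

\begin{pf}
We have $\|\xi x\|^2=\tau(x^*ax)$ and $\|x\xi\|^2=\tau(xbx^*)$, with positive
$a,b\in Q_n$ of the same trace. After rescaling, we may assume $a,b\le1$. We
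use the exhaustion argument of \cite{KP}. Take a maximal family of nonzero
$z_i\in Q_n$ with
\[
 a'=1-a-\sum_iz_i^*z_i\ge0,\qquad b'=1-b-\sum_iz_iz_i^*\ge0 .
\]
The family is countable, and $\tau(a')=\tau(b')$. If these traces were nonzero,
then $a'\ge\delta q_1$ and $b'\ge\delta q_2$ for some $\delta>0$ and nonzero
projections $q_1,q_2\in Q_n$. As $Q_n$ is a factor, we could add to the family
a small nonzero element of $q_2Q_nq_1$. So $a'=b'=0$, and we take
$\zeta=(z_i)_i\in\bigoplus_iL^2M$.
\end{pf}

\begin{lem}\label{infprod}
For $j\ge1$, let $W_j\in\cS$ and let $\xi_j\in W_j^{M_j}$ be tracial. Put
$W_{k,j}=W_{k+1}\bx\cdots\bx W_j$ for $0\le k<j$. Then there are $V_k\in\cS$,
tracial vectors $\Omega_k\in V_k$, and unitary identifications
$V_k=W_{k,j}\bx V_j$ of bimodules such that
\[
 \Omega_k=\xi_{k+1}\bx\cdots\bx\xi_j\bx\Omega_j ,
\]
and the vectors $v\bx\Omega_j$, with $j>k$ and bounded $v\in W_{k,j}$, are
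dense in $V_k$.
\end{lem}

\begin{pf}
The maps $R_{\xi_{j+1}}:W_{k,j}\to W_{k,j+1}$ are isometric, left $M$-linear
and right $M_{j+1}$-linear. Let $V_k$ be their inductive limit as a Hilbert
space. It carries a normal left action of $M$, and a commuting right action of
$\bigcup_mM_m$ by bounded operators.

Suppose that $v\in W_{k,j}$ satisfies $\|vx\|\le c\|x\|_2$ for $x\in M$. Since
the $L_{\xi_i}$ are isometries, every $v\bx\xi_{j+1}\bx\cdots\bx\xi_m$
satisfies the same bound. So the image of $v$ in $V_k$ satisfies it for
$x\in\bigcup_mM_m$, and the cyclic right module which it generates embeds in
$L^2M$. Such vectors are dense. Hence the right action extends to a normal
action of $M$.

Let $\Omega_k$ be the image of $\xi_{k+1}$. It is tracial, because all the
finite products $\xi_{k+1}\bx\cdots\bx\xi_m$ are. The functor $W_{k,j}\bx-$
preserves inductive limits of left modules along isometries. This gives a left
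$M$-linear unitary $V_k\cong W_{k,j}\bx V_j$, which takes the image of $v$ to
$v\bx\Omega_j$. It is right $M_m$-linear for all $m$, so it is a bimodule map.

Finally, for $j\ge n$ the image of $W_{k,j}^{M_n}$ lies in $V_k^{M_n}$, and it
generates the image of $W_{k,j}$ as a left module. Thus $V_k=[MV_k^{M_n}]$, and
$V_k\in\cS$.
\end{pf}

\begin{prop}\label{commS}
If $(Y,e)\in\cS'$, then $Y\in\cT$ and $e_W=u_{W,Y}^{-1}$ for all $W\in\cS$.
\end{prop}

\begin{pf}
Let $Y_n$ be the closed subspace of those $y\in Y$ for which
\begin{equation}\label{good}
 e_W(y\bx\xi)=\xi\bx y\qquad\text{for all }W\in\cS
 \text{ and all bounded }\xi\in W^{M_n}.
\end{equation}
It is an $M_n$-$M_n$ subbimodule, and $Y_n\subset Y_{n+1}$. Taking $W=L^2M$ and
$\xi\in Q_n$, we see that $Y_n\subset Y^{Q_n}$. So the closure $Y_\infty$ of
$\bigcup_nY_n$ is an $M$-$M$ subbimodule which belongs to $\cT$. The vectors
$y\bx\xi$ in (\ref{good}) generate $Y_\infty\bx W$ as a right module. Hence
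$e_W$ coincides there with $u_{W,Y_\infty}^{-1}$.

It remains to prove $Y_\infty=Y$. The unitary $e_W$ maps $Y_\infty\bx W$ onto
$W\bx Y_\infty$, so $e$ restricts to a half-braiding of $Y\ominus Y_\infty$.
Passing to this complement, we may assume that $Y_n=0$ for all $n$, and we have
to show that $Y=0$.

For bounded vectors $v,\xi$ in an object $W$ of $\cS$, we define operators on
$Y$ by
\[
 C(v,\xi)=L_v^*\,e_W\,R_\xi,\qquad C(\xi)=C(\xi,\xi).
\]
The operator $L_v^*$ commutes with left module maps acting on the remaining
tensor factors, and $R_\xi$ commutes with right module maps acting on them.
For bounded $v',\xi'\in W'$, the identity (\ref{hb}) therefore gives
\begin{align}
 C(v\bx v',\xi\bx\xi')
 &=L_{v'}^*L_v^*(1\bx e_{W'})(e_W\bx1)R_{\xi'}R_\xi \nonumber\\
 &=L_{v'}^*\,e_{W'}\,L_v^*R_{\xi'}\,e_W\,R_\xi
 =C(v',\xi')\,C(v,\xi). \label{mult}
\end{align}
Let $\cC_n$ be the set of all $C(\xi)$, where $W\in\cS$ and $\xi\in W^{M_n}$ is
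tracial. It consists of contractions and contains $1$. It is a semigroup by
(\ref{mult}). It is convex, because naturality gives
\[
 C(\sqrt t\,\xi\oplus\sqrt{1-t}\,\xi')=tC(\xi)+(1-t)C(\xi'),\qquad 0\le t\le1 .
\]

Suppose that $y\in Y$ is fixed by $\cC_n$. For tracial $\xi$, both $L_\xi$ and
$e_WR_\xi$ are isometries, so $C(\xi)y=y$ implies $e_WR_\xi y=L_\xi y$. By
Lemma \ref{complete} and naturality, this equality then holds for all bounded
$\xi\in W^{M_n}$. Hence $y\in Y_n=0$.

It follows, as in the ergodic theorem of Alaoglu and Birkhoff \cite{AB}, that
any finitely many vectors $z_1,\dots,z_r\in Y$ can be made arbitrarily small by
one element of $\cC_n$. Indeed, the closure of
$\{(Cz_1,\dots,Cz_r)\mid C\in\cC_n\}$ is convex and invariant under the
contractions in $\cC_n$. Its unique element of minimal norm is fixed by
$\cC_n$, so it is zero.

Let $y_1,y_2,\dots$ be dense in $Y$. By the last paragraph, we can choose
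inductively $W_j\in\cS$ and tracial vectors $\xi_j\in W_j^{M_j}$ such that
\[
 \|C(\xi_j)C(\xi_{j-1})\cdots C(\xi_{k+1})y_l\|<1/j
 \qquad\text{for all }0\le k<j\text{ and }l\le j .
\]
We apply Lemma \ref{infprod} to this sequence. By (\ref{mult}),
\[
 C(\Omega_k)=C(\Omega_j)C(\xi_j)\cdots C(\xi_{k+1})\qquad\text{for all }j>k,
\]
and $C(\Omega_j)$ is a contraction. Letting $j\to\infty$, we get
$C(\Omega_k)=0$ for every $k$. Using (\ref{mult}) once more, we obtain
\[
 L_{v\bx\Omega_k}^*\,e_{V_0}\,R_{\Omega_0}
 =C(\Omega_k)\,C(v,\xi_1\bx\cdots\bx\xi_k)=0
\]
for all $k\ge1$ and all bounded $v\in W_{0,k}$. The vectors $v\bx\Omega_k$ are
dense in $V_0$, so the ranges of the operators $L_{v\bx\Omega_k}$ span a dense
subspace of $V_0\bx Y$. Hence the isometry $e_{V_0}R_{\Omega_0}$ is zero, which
means that $Y=0$.
\end{pf}

\begin{thm}\label{main1}
Let $\cB$ be a unitary braided category, and let $M$ be the limit of its
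Longo-Rehren tower. The forgetful functors give equivalences $\cT'\simeq\cS$
and $\cS'\simeq\cT$ of tensor categories, and the canonical functors
$\cT\to\cT''$ and $\cS\to\cS''$ are equivalences. Moreover, there are unitary
braided equivalences
\[
 Z(\cT)\simeq\cB^\oplus,\qquad Z(\cS)\simeq(\cB^{rev})^\oplus .
\]
If $\cB$ is fusion, then $M$ is the injective {\rm II}$_1$ factor.
\end{thm}

\begin{pf}
By Lemma \ref{flip} and Proposition \ref{commT}, a bimodule has a half-braiding
with $\cT$ if and only if it belongs to $\cS$, and then it has exactly one.
Since $u$ is natural in both variables, all bimodule maps respect these
half-braidings. So the forgetful functor identifies $\cT'$ with $\cS$. In the
same way, Proposition \ref{commS} identifies $\cS'$ with $\cT$. Under these
identifications the canonical functors are the identities.

Both centers are now identified with $\cS\cap\cT$. The braiding from $Y\bx W$
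to $W\bx Y$ is $u_{Y,W}$ in $Z(\cT)$, and $u_{W,Y}^{-1}$ in $Z(\cS)$. We
conclude by Proposition \ref{intersection}.
\end{pf}

\begin{rem}
The proof of Proposition \ref{commT} uses only that the maps $e_W$ are bounded
and invertible. Hence $Z(\cT)$ does not change if we drop the unitarity of
half-braidings, and it is the Drinfeld center in the usual algebraic sense.
\end{rem}

\section{Application to bicommutant categories over injective factors}

We now move the category $\cT$ to factors of other types. Let $P$ be any
factor, put $\hat M=M\bar\otimes P$, and consider the fully faithful tensor
functor
\[
 \iota:\Bim(M)\longrightarrow\Bim(\hat M),\qquad \iota(W)=W\otimes L^2P .
\]
It is compatible with conjugation. For $Y\in\Bim(\hat M)$ we have natural
identifications $Y\bx\iota(W)=Y\bx_MW$ and $\iota(W)\bx Y=W\bx_MY$, in which
both actions of $P$ take place on $Y$. Let $\hat\cS$ be the full subcategory of
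those $Y\in\Bim(\hat M)$ whose restriction ${}_MY_M$ belongs to $\cS$.

\begin{lem}\label{transport}
The forgetful functors identify $\iota(\cT)'$ with $\hat\cS$, and $\hat\cS'$
with the full subcategory of bimodules isomorphic to objects of $\iota(\cT)$.
In both cases the half-braidings are given by $u$.
\end{lem}

\begin{pf}
A half-braiding of $Y$ with $\iota(\cT)$ is a half-braiding of ${}_MY_M$ with
$\cT$ which commutes with the two actions of $P$. These actions are by
endomorphisms of ${}_MY_M$, and $u$ is natural. So the first claim follows from
Theorem \ref{main1}. In particular, $\hat\cS$ is a tensor subcategory, and for
$Y_0\in\cT$ the bimodule $\iota(Y_0)$ has the half-braiding
$e^0_W=u_{W,Y_0}^{-1}$ with $\hat\cS$.

Conversely, let $(Y,e)\in\hat\cS'$. Consider
$G=L^2M\otimes L^2P\otimes L^2P$, where $P$ acts from the left on the first
copy of $L^2P$ and from the right on the second. Then $G\in\hat\cS$, and
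$\End(G)$ is the factor $P^{op}\bar\otimes P$ generated by the two remaining
actions. By naturality, the unitary
\[
 e_G:Y\bx G=Y\otimes L^2P\longrightarrow L^2P\otimes Y=G\bx Y
\]
intertwines the $P$-$P$ bimodule structures on the first tensor factors. So
${}_PY_P$ is a multiple of the irreducible bimodule $L^2P$, and we may assume
that $Y=\iota(Y_0)$ with $Y_0\in\Bim(M)$. We restrict $e$ to $\iota(\cS)$ and
apply Proposition \ref{commS}. This shows that $Y_0\in\cT$ and that $e=e^0$ on
$\iota(\cS)$.

The unitary $(e^0_G)^*e_G$ lies in
$\End(Y\bx G)=\End(Y_0)\bar\otimes\End(G)$, and it commutes with $\End(G)$.
Hence $e_G=e^0_G(w\bx1)$ for a unitary $w\in\End(Y)$. Since $G\bx G$ is a
multiple of $G$, naturality gives $e_{G\bx G}=e^0_{G\bx G}(w\bx1)$. On the
other hand, (\ref{hb}) and the naturality of $e^0$ in $Y$ give
$e_{G\bx G}=e^0_{G\bx G}(w^2\bx1)$. So $w=1$.

For any $W\in\hat\cS$ we have
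\[
 G\bx W\bx G=L^2P\otimes W\otimes L^2P\cong\iota({}_MW_M)\bx G .
\]
Thus $e$ and $e^0$ agree on $G\bx W\bx G$, as well as on $G$. By (\ref{hb}),
$1\otimes e_W\otimes1=1\otimes e_W^0\otimes1$, and so $e_W=e^0_W$.
\end{pf}

\begin{thm}\label{main2}
Let $\cB$ be a unitary braided fusion category, and let $\cR$ be an injective
factor not of type {\rm I}, for instance the one of type {\rm III}$_1$. Then
there is a bicommutant category $\cT_\cB$, full in $\Bim(\cR)$, with a unitary
braided equivalence
\[
 Z(\cT_\cB)\simeq\cB\otimes_{\rm Vec}{\rm Hilb}.
\]
If $\cB$ is modular, then the full tensor subcategory of $\Bim(\cR)$ generated
by $\cT_\cB$ and $\cT_\cB'$ has trivial commutant: this commutant consists of
the multiples of $L^2\cR$ with their trivial half-braidings.
\end{thm}

\begin{pf}
The factor $M$ is the injective II$_1$ factor, so $M\bar\otimes\cR\cong\cR$ by
the classification of injective factors \cite{C2, Haagerup}. We take $P=\cR$
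and $\cT_\cB=\iota(\cT)$. By Lemma \ref{transport}, this is a bicommutant
category. Its center is that of $\cT$, which was computed in
Theorem \ref{main1}.

Let $(Y,e)$ belong to the commutant of the category generated by $\cT_\cB$ and
$\cT_\cB'=\hat\cS$. We restrict $e$ to each of the two categories. By
Lemma \ref{transport}, $Y\cong\iota(Y_0)$ with $Y_0\in\cS\cap\cT$, and $e$ is
given by $u_{Y_0,\,\cdot}$ on $\cT_\cB$ and by $u_{\,\cdot,Y_0}^{-1}$ on
$\hat\cS$. The two formulas must agree on each $\iota(X_\lambda)$. By
Proposition \ref{intersection}, $Y_0$ therefore has trivial double braiding
with every object of $\cB$. If $\cB$ is modular, then $Y_0$ is a multiple of
$L^2M$, and $e$ is trivial on the generators. By (\ref{hb}) it is trivial
everywhere.
\end{pf}

\begin{rem}
{\rm (1)} Theorem \ref{main2} applies to the representation category of a
finite group, and to the category of super Hilbert spaces. So the center of a
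bicommutant category can be symmetric and nontrivial, while the center of a
unitary fusion category is always modular \cite{Muger}.\\
{\rm (2)} By the criterion adopted in \cite{H1}, namely that the center be the
prescribed modular category, $\cT_\cB$ is a value on the point for the
Reshetikhin-Turaev theory of $\cB$. We do not construct an extended field
theory or a conformal net. Nor do we provide an absorbing object in $\cT_\cB$.
Such objects play an important role in \cite{HP, H2}, but they are not required
by the definition of a bicommutant category in \cite{H1, HP}.
\end{rem}

\end{document}
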